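\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\de}{\delta}
\newcommand{\pa}{\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\fc}{\mathfrak c}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Brownian Motion of a Charged Particle\\ Coupled to Thermal Radiation}
\author{Claude}
\date{Autonomous unpublished manuscript}
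\maketitle

\begin{abstract}
We establish diffusion for a classical extended charge coupled to the Maxwell field, or to a scalar wave field, in thermal equilibrium in $\R^3$. The nonzero charge and the positive temperature are arbitrary and fixed. The limit speed of the particle is assumed to be smaller than the wave speed. The rescaled trajectory converges to a nondegenerate Brownian motion, velocity correlations decay faster than any power, and the flow seen from the particle is a Kolmogorov flow. The proof combines the modulation equation on the solitary manifold, the strong Huygens principle and the Poincar\'e inequality for the Gibbs measure.
\end{abstract}

\section{Introduction}

We prove that a classical charge immersed in thermal radiation performs Brownian motion on large scales. The dynamics is Hamiltonian and translation invariant, and randomness enters only through the initial data. No parameter of the system is sent to a limit.

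A particle with position $q$ and momentum $p$ is coupled either to the Maxwell field,
\begin{equation}\label{M}
\left\{\begin{array}{l}
\dot E=\curl B-\dot q\,\rho(x-q),\quad \dot B=-\curl E,\quad \dv E=\rho(x-q),\quad \dv B=0,\\[3pt]
\dot q=v(p),\qquad \dot p=\int (E+\dot q\times B)\,\rho(x-q)\,dx,
\end{array}\right.
\end{equation}
or to a scalar field,
\begin{equation}\label{S}
\ddot\phi=\Delta\phi-\rho(x-q),\qquad \dot q=v(p),\qquad \dot p=\int\phi\,\nabla\rho(x-q)\,dx .
\end{equation}
Here $x\in\R^3$, and the velocity and the kinetic energy are
\begin{equation}\label{K}
v(p)=\nabla K(p),\qquad K(p)=c\sqrt{1+p^2},\qquad 0<c<1 .
\end{equation}
The real charge density satisfies
\begin{equation}\label{rho}
\rho\in C_0^\infty(\R^3)\ \text{is radial},\qquad \rho(x)=0\ \text{for}\ |x|\ge r,\qquad \int\rho\,dx\ne0 .
\end{equation}
Thus the Wiener condition $\hat\rho(k)\neq 0$ is required at $k=0$ only.

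In the Gibbs state at inverse temperature $\beta$, we have $q(0)=0$, and $p(0)$ has density proportional to $e^{-\beta K}$. The field is the Coulomb field of the charge plus an independent free field in Gaussian equilibrium. Our main result is the convergence in law
\begin{equation}\label{BM}
\lambda^{-1/2}q(\lambda t)\ \Longrightarrow\ \sqrt{2D}\,\mathsf B(t),\qquad \lambda\to\infty,\qquad 0<D<\infty,
\end{equation}
where $\mathsf B$ is the standard Brownian motion in $\R^3$. We also prove return to equilibrium, with a rate.

The question of how thermal radiation randomizes the motion of a charge goes back to Einstein and Hopf \cite{EH}. At zero temperature the answer is opposite to \eqref{BM}. For $c=1$, under the Wiener condition, finite energy solutions converge locally to solitons and the velocity has a limit \cite{KS,IKM}. See \cite{IKS,IKV,Sp} for the scattering theory and \cite{Ko} for recent work.

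At positive temperature the field is usually coupled through finitely many fixed modes, as in the dipole approximation \cite{FKM}. In that setting Jak\v si\'c and Pillet \cite{JP} proved return to equilibrium for confined systems. Brownian motion has been derived from classical mechanics for the periodic Lorentz gas \cite{BuS}, where the medium has no dynamics, and in the limits of large mass \cite{DGL} or low density \cite{BGS}. The closest results for a translation invariant particle--field system are quantum. De Roeck and Fr\"ohlich \cite{DF} and De Roeck and Kupiainen \cite{DK} proved diffusion for a lattice particle of large mass, with an internal degree of freedom, at weak coupling. To our knowledge, neither \eqref{BM} nor ergodicity was known for \eqref{M} or \eqref{S}, even for small charge.

The restriction $c<1$ is essential for our proof, since it bounds the time during which a wave stays in contact with the particle. Any $c<1$ is allowed, but the customary value $c=1$ is not covered.

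Our approach starts from the method of Komech, Kopylova and Spohn \cite{KKS}, which develops that of Buslaev and Perelman \cite{BP}. In that method a state is split into a soliton and a transversal component. The transversal component escapes by the Huygens principle, the soliton parameters obey a modulation equation quadratic in this component, and the linearized problem reduces to an explicit finite matrix. In \cite{KKS} the quadratic term is an integrable error. At positive temperature the transversal component is continually renewed, and the same term becomes the source of diffusion. The proof has four ingredients.
\medskip

I. By the strong Huygens principle, the momentum together with the waves touching the particle is a Markov process. We use the plane wave representation of Lax and Phillips \cite{LP}. The idea of extracting a Markov process from the Lax--Phillips structure appears in \cite{JP}.

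II. A particle of large momentum is heavy, and the modulation equation can then be computed to leading order. Its derivative in the incoming wave has rank three. Hence any infinitesimal perturbation of the state can be cancelled \emph{exactly} by an incoming wave (Lemma \ref{control}).

III. A suitable incoming wave makes a slow particle heavy and afterwards exerts no force (Lemma \ref{kick}). This is why no smallness of the charge is needed.

IV. Gaussian integration by parts turns the cancellation into a gradient bound, as in \cite{HM}. The bound is a reverse Poincar\'e inequality in the sense of \cite{BGL}, localized to an event of fixed positive probability. Together with the Poincar\'e inequality for the Gibbs measure, it gives a weak Poincar\'e inequality of the type of \cite{RW}.
\medskip

Section 2 states the main result, and Section 3 proves the Markov property. In Sections 4 and 5 we derive the main result from two propositions. These are proved in Sections 6--9 by an analysis of the linearized dynamics. Two computations are placed in Appendices A and B.

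\section{Main results}
\subsection{Existence of dynamics}

We treat both systems at once. For $\om\in S^2$ put $J=I-\om\otimes\om$ in the case \eqref{M}, and $J=\om\otimes\om$ in the case \eqref{S}. The field is described by plane wave amplitudes $w(s,\om,t)\in\operatorname{Ran}J$, $s\in\R$. Define
\[
\ka(s)=(8\pi^2)^{-1/2}\int_{x\cdot\om=s}\rho\,dS,\qquad \bar\ka=\int\ka\,ds\ne0 .
\]
The function $\ka$ is smooth, even, and supported in $[-r,r]$. Along a trajectory we write
\begin{equation}\label{not}
\begin{gathered}
u=t-q(t)\cdot\om,\qquad \al=\dot u=1-v\cdot\om,\qquad \ka_t=\ka(s+u),\qquad \ka_t'=\ka'(s+u),\\
m=Jv/\al,\qquad Gz=z+(m\cdot z)\,\om,\qquad G^*y=Jy+(\om\cdot y)\,m,
\end{gathered}
\end{equation}
where $z\in\operatorname{Ran}J$ and $y\in\R^3$. Note that $1-c<\al<1+c$. In Appendix A we show that both systems take the form
\begin{equation}\label{sys}
\dot q=v(p),\qquad \dot p=\int\al\,\ka_t'\,Gw,\qquad \dot w=-\ka_t'\,Jv .
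\end{equation}
Integrals without differentials are pairings of distributions on $\R\times S^2$. We call $\{|s+u(t,\om)|\le r\}$ the \emph{window} at time $t$. The particle interacts with $w$ only in the window.

Let $H^j$ be the Sobolev spaces on $\R\times S^2$, and $\|w\|=\|w\|_{H^{-3}}$. All amplitudes take values in $\operatorname{Ran}J$. White noise restricted to a bounded set lies almost surely in $H^{-2}$, and its norm there has Gaussian tails.

\begin{prop}\label{exist}
i) For all data with $w(0)\in H^{-3}_{\rm loc}$, the system \eqref{sys} has a unique global solution. The difference $w(t)-w(0)$ is smooth and is supported in the union of the windows between the times $0$ and $t$.

ii) Let $t$ and $q(0)$ be bounded, and $j,l\ge0$. Then $w(t)-w(0)$ is bounded in $H^l$ uniformly in the data. For $w(0)\in H^{-j}$, the triple $(q(t),p(t),w(t)-w(0))\in\R^6\times H^l$ is a smooth function of the data. Its first and second derivatives are bounded by $\exp C(1+\|w(0)\|_{H^{-j}})$.
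\end{prop}

\begin{proof}
Since $|v|<c$, only a bounded range of $s$ is involved in bounded time. So \eqref{sys} is an ordinary differential equation with smooth right hand side in $\R^6\times H^{-j}$. The third equation gives the assertions on the support and size of $w(t)-w(0)$. All derivatives of $v$ are bounded. Hence the right hand side and its derivatives are bounded by $C(1+\|w(0)\|_{H^{-j}})$ along the solution. Global existence follows, and Gronwall's lemma bounds the derivatives.
\end{proof}

\subsection{Gibbs measure and main result}

The state seen from the particle is $(p(t),f_t)$, where $f_t(y,\om)=w(y-u(t,\om),\om,t)$. By translation invariance it evolves under an autonomous flow $S_t$. We take $q(0)=0$, so that $f_0=w(0)$.

\begin{definition}
i) The Gibbs measure $\mu$ is the law of $(p,f)$, where $p$ has density proportional to $e^{-\beta K(p)}$ and $f$ is an independent white noise with covariance $\beta^{-1}J$.

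ii) The local state is $X_t=(p(t),f_t|_{\cW})$, where $\cW=(-r,r)\times S^2$.
\end{definition}

By Appendix A, this is the Gibbs state described in the Introduction. We write $\E$ for expectation under $\mu$.

\begin{theorem}\label{main}
Let \eqref{K} and \eqref{rho} hold, and $\beta>0$. Then for both systems \eqref{M} and \eqref{S}:

i) The flow $S_t$ preserves $\mu$ and is a Kolmogorov flow. In particular, it is mixing.

ii) There exist $C,\gamma>0$ such that for every measurable $g$ with $|g|\le1$,
\begin{equation}\label{decay}
\big\|\,\E[g(X_t)\mid X_0]-\E g(X_0)\,\big\|_{L^2(\mu)}\le Ce^{-\gamma\log^2t},\qquad t\ge1 .
\end{equation}

iii) The Green--Kubo integral $D=\frac13\int_0^\infty\E[\dot q(0)\cdot\dot q(t)]\,dt$ is finite and positive, and $\E|q(t)|^2=6Dt+O(1)$. The convergence \eqref{BM} holds in $C([0,1];\R^3)$ for every initial law which is absolutely continuous with respect to $\mu$.
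\end{theorem}

\section{Invariance and Markov property}

\begin{lemma}\label{inv}
The flow $S_t$ preserves $\mu$.
\end{lemma}

\begin{proof}
Let $q(0)$ vary, and consider the measure $dq\otimes\mu$ on the data $(q,p,w)$. The force in \eqref{sys} is $\mathbf e+v\times\mathbf b$, where $\mathbf e=\int\ka_t'w$ and $\mathbf b=\int\ka_t'\,\om\times w$ do not depend on $p$. Its divergence in $p$ vanishes, since $v$ is a gradient. Denote by $\mathcal V_t$ the vector field \eqref{sys}. Integration by parts in $q$, $p$ and $w$ gives
\[
\int\mathcal V_t\Psi\,dq\,d\mu=\beta\int\Big(v\cdot\mathbf e-\int\ka_t'\,Jv\cdot w\Big)\Psi\,dq\,d\mu=0 .
\]
Take a smooth cylindrical function, bounded with its derivatives and compactly supported in $q$. Let $\Psi_t$ be its composition with the evolution from time $t$ to a fixed time. Then $\pa_t\Psi_t=-\mathcal V_t\Psi_t$, and Proposition \ref{exist} justifies the above identity for $\Psi_t$. So $dq\otimes\mu$ is invariant.

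For fixed $t$ and $q$, the shift $w\mapsto f_t$ preserves white noise. In the variables $(q,p,f)$ the evolution acts by $S_t$ on $(p,f)$ and translates $q$ by a function of $(p,f)$. Integrating out $q$ proves the lemma.
\end{proof}

\begin{lemma}\label{markov}
Under $\mu$, the process $(X_t)_{t\in\R}$ is stationary and Markov. It generates the whole $\sigma$-algebra.
\end{lemma}

\begin{proof}
The window moves monotonically towards $s=-\infty$. Therefore $(X_t)_{t\ge0}$ is a function of $X_0$ and $w(0)|_{s<-r}$, while $(X_t)_{t\le0}$ is a function of $X_0$ and $w(0)|_{s>r}$. These three objects are independent. Hence past and future are conditionally independent given $X_0$, and stationarity gives the Markov property at all times.

The path $p(\cdot)$ determines $w(t)-w(0)$. Together with $X_t$, it thus determines $w(0)$ in the interior of the window at time $t$. For rational $t$ these interiors cover $\R\times S^2$.
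\end{proof}

\section{Decay of correlations}

Denote a local state by $x=(p,w_0)$, with $w_0$ extended by zero to an element of $H^{-3}$, and keep the letter $\mu$ for its law. Put $P_tg(x)=\E[g(X_t)\mid X_0=x]$. Let $\nabla$ be the gradient along $\R^3\times L^2(\cW)$. We call $g$ \emph{cylindrical} if it is a smooth function, bounded with its derivatives, of $p$ and of finitely many pairings of $w_0$ with elements of $C_0^\infty(\cW)$.

The next two propositions are proved in Sections 6--9, with the same $T$.

\begin{prop}\label{grad}
There exist $T,C>0$ with the following property. For every cylindrical $g$ with $|g|\le1$ there is a $C^1$ function $\tilde g$ with $|\tilde g|\le1$ such that
\begin{equation}\label{rev}
|\tilde g-P_Tg|\le C\sigma,\qquad |\nabla\tilde g|\le\Theta\,\sigma .
\end{equation}
Here $\sigma^2=P_T(g^2)-(P_Tg)^2$ and $\Theta(x)=(1+|p|)^2e^{C(1+\|w_0\|)}$.
\end{prop}

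\begin{prop}\label{cob}
There is no measurable function $U$ such that $q(T)=U(X_0)-U(X_T)$ almost surely.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main} i), ii)]
{\it Step i)} Every log-concave probability measure on $\R^3$ satisfies a Poincar\'e inequality \cite{Bob}. Gaussian measures do so as well, and the inequality tensorizes \cite{BGL}. Hence $\Var\Psi\le C\,\E|\nabla\Psi|^2$ for functions of the local state.

For $L\ge1$ choose a smooth cutoff $0\le\psi_L\le1$ with uniformly bounded gradient. Let it equal $1$ when $\max(|p|,\|w_0\|^2)\le L$, and $0$ when this maximum exceeds $2L$. Then $\mu(\psi_L\neq1)\le Ce^{-\gamma L}$, and $\Theta\le e^{C\sqrt L}$ on the support of $\psi_L$. By \eqref{rev},
\begin{align*}
\Var P_Tg&\le3\,\E|P_Tg-\tilde g|^2+3\,\E(1-\psi_L)^2+C\,\E|\nabla(\psi_L\tilde g)|^2\\
&\le e^{C_1\sqrt L}\,\E\sigma^2+Ce^{-\gamma L}.
\end{align*}
Stationarity gives $\E\sigma^2=\Var g-\Var P_Tg$. By approximation in $L^2$, the resulting inequality holds for all measurable $g$ with $|g|\le1$.

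{\it Step ii)} Apply it to $P_{nT}g$, and put $d_n=\Var P_{nT}g$. Then
\[
d_{n+1}\le e^{C_1\sqrt L}(d_n-d_{n+1})+Ce^{-\gamma L},
\]
and therefore $d_n\le(1+e^{-C_1\sqrt L})^{-n}+Ce^{-\gamma L}$. For large $n$ choose $L$ by $e^{C_1\sqrt L}=\sqrt n$. This gives \eqref{decay}, because $\Var P_tg$ is nonincreasing in $t$.

{\it Step iii)} Let $\Psi$ be a bounded function of $(X_t)_{|t|\le a}$. By the Markov property and \eqref{decay}, its conditional expectation given $(X_t)_{t\le-b}$ tends to $\E\Psi$ as $b\to\infty$. Such $\Psi$ are dense in $L^2(\mu)$ by Lemma \ref{markov}. So the generating process $X_t$ has trivial remote past, which is the Kolmogorov property.
\end{proof}

\section{Brownian asymptotics}

Here we prove Theorem \ref{main} iii) by the martingale method of \cite{GL}. The velocity is bounded and has mean zero. By \eqref{decay}, the integral defining $D$ converges, and
\[
\E|q(t)|^2=2\int_0^t(t-t')\,\E[\dot q(0)\cdot\dot q(t')]\,dt'=6Dt+O(1).
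\]
Moreover, $U=\int_0^\infty P_tv\,dt$ belongs to $L^2(\mu)$. The sequence
\[
M_n=q(nT)+U(X_{nT})-U(X_0)
\]
is a square integrable martingale with stationary ergodic increments. Comparing the growth of the variances, we find $\E|M_1|^2=6DT$. Proposition \ref{cob} says that $M_1\not\equiv0$, so $D>0$. By rotation invariance, the covariance of $M_1$ is $2DT\cdot I$.

Such martingales satisfy the functional central limit theorem \cite[Section 18]{Bil}. Since $U\in L^2$, we have $n^{-1/2}\max_{j\le n}|U(X_{jT})|\to0$ in probability. Together with $|\dot q|<1$, this proves \eqref{BM} under $\mu$.

Finally we use the following theorem \cite{Zw}. Let $S$ be an ergodic transformation preserving $\mu$, and let $R_\lambda$ be random elements of a separable metric space with $\operatorname{dist}(R_\lambda\circ S,R_\lambda)\to0$ in probability. If $R_\lambda$ converges in law under $\mu$, then it has the same limit under every absolutely continuous probability measure. For $S=S_T$ and the paths in \eqref{BM}, the distance is at most $2T\lambda^{-1/2}$. This proves Theorem \ref{main}, given Propositions \ref{grad} and \ref{cob}.

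\section{Projection onto solitary manifold}
\subsection{Modulation equation}

The solitons of \eqref{sys} are the solutions with constant $v$ and $w=-m\ka_t$. For a general solution define the transversal component $Z=w+m\ka_t$. Since $\pa_t\ka_t=\al\ka_t'$ and $\int\ka\ka'\,ds=0$, the system becomes
\begin{equation}\label{sysZ}
\dot q=v(p),\qquad \dot p=F:=\int\al\ka_t'\,GZ,\qquad \dot Z=\dot m\,\ka_t,\qquad \dot m=\al^{-1}G^*v'(p)F .
\end{equation}
The force is linear in $Z$. We remove this term by passing to the parameter
\begin{equation}\label{Pi}
\Pi=p-\int\ka_t\,GZ+\|\ka\|_{L^2(\R)}^2\int_{S^2}\Big(m+\tfrac12|m|^2\om\Big)d\om .
\end{equation}
It plays the role of the momentum of the symplectic projection in \cite{KKS}.

\begin{lemma}
The modulation equation holds:
\begin{equation}\label{mod}
\dot\Pi=-\int\ka_t\,(\dot m\cdot Z)\,\om .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{not} and \eqref{sysZ},
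\[
\frac d{dt}\int\ka_t\,GZ=F+\int\ka_t(\dot m\cdot Z)\,\om+\|\ka\|_{L^2(\R)}^2\int_{S^2}G\dot m\,d\om .
\]
It remains to note that $G\dot m=\frac d{dt}(m+\frac12|m|^2\om)$.
\end{proof}

\subsection{Large momenta}\label{heavy}

Write $p=e/\ve+\tilde p$, where $|e|=1$ and $\tilde p=0$ at the initial moment. Let $y_\perp$ denote the component of $y$ orthogonal to $e$. Then
\[
v(p)=\frac{c\,(e+\ve\tilde p)}{\sqrt{\ve^2+|e+\ve\tilde p|^2}} .
\]
So $v(p)$ and $\ve^{-1}v'(p)$ extend smoothly to $\ve=0$. There $v=ce$ and $\ve^{-1}v'(p)y=c\,y_\perp$, independently of $\tilde p$.

Consequently, \eqref{sysZ} is a differential equation for $(q,\tilde p,Z)\in\R^6\times H^{-4}$ which is smooth in $(e,\ve)$ up to $\ve=0$. The functions $\ve^{-1}\dot\Pi\in\R^3$ and $\ve^{-1}\dot Z\in H^1$ of these variables are smooth up to $\ve=0$ as well. All derivatives are bounded on bounded sets when $\ve$ is small. Therefore, for bounded times and bounded initial $(q,Z)$, all these quantities and their first variations differ by $O(\ve)$ from their values at $\ve=0$.

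At $\ve=0$ the particle moves with velocity $ce$, and $Z$ is constant. For any amplitude $k$ put
\[
y_k(t,\om)=G\int\ka(s+u(t,\om))\,k(s,\om)\,ds,
\]
with $u$ and $G$ taken along this straight line. Then at $\ve=0$
\begin{equation}\label{lim}
F=\int_{S^2}\dot y_Z\,d\om,\qquad \ve^{-1}\dot\Pi=N(t,Z):=-c\int_{S^2}\frac{\om}{\al}\,(y_Z\cdot F_\perp)\,d\om .
\end{equation}

\section{Solving the linearized equation}
\subsection{Zones of the incoming wave}

Since $q(0)=0$, we have $(1-c)t<u<2t$ for $t>0$. For a large $\ell$, fixed in Lemma \ref{kick}, define
\[
t_0=0,\qquad s_j=2t_j+r,\qquad t_{j+1}=\frac{s_j+\ell+r}{1-c},\qquad I_j=(-s_j-\ell,-s_j),\qquad T=t_4 .
\]
The window lies in $\{s\ge-s_j\}$ for $0\le t\le t_j$, and in $\{s\le-s_j-\ell\}$ for $t\ge t_{j+1}$. Thus it meets the zone $I_j$ only for $t_j<t<t_{j+1}$. Put
\[
\cO=(-s_4-1,-r)\times S^2,\qquad \cO_T=(-s_4,-s_3-\ell)\times S^2 .
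\]
The window at time $T$ lies in $\cO_T$. Given $X_0=x$, the state $X_T$ is a function of the white noise $W=w(0)|_{\cO}$.

Let $\theta(s)$ be the continuous function which is $0$ to the right of $I_1$, linear on $I_1$, and $1$ to the left of $I_1$.

\begin{lemma}\label{kick}
There exist $\ell$ and a smooth $Y_0(\om)$ such that $h=\theta(s)Y_0(\om)\in L^2(\cO)$ satisfies, along every trajectory,
\[
\Big|\int_{t_1}^{t_2}\Big(\int\al\ka_t'\,Gh\Big)dt\Big|\ge\frac{|\bar\ka|}4,\qquad\text{and}\qquad \int\al\ka_t'\,Gh=0\quad\text{for } t_2\le t\le T .
\]
\end{lemma}

\begin{proof}
The second assertion holds since $\theta=1$ in the window and $\int\ka'\,ds=0$.

Fix $\om_0$ and a unit vector $n_0\in\operatorname{Ran}J(\om_0)$. At $\om=\om_0$ the number $n_0\cdot Gn_0$ equals $1$ in the case \eqref{M} and $1/\al$ in the case \eqref{S}. Take $Y_0=\varphi Jn_0$, where $\varphi\ge0$ has integral $1$ and small support near $\om_0$. Then $\varphi/2\le n_0\cdot GY_0\le C\varphi$ for all $|v|\le c$. Integrating by parts in $s$ and using $\al\,dt=du$, we write the $n_0$-component of the first integral as
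\[
\frac1\ell\int_{S^2}\int_\R\Big(\int_{I_1}\ka(s+u)\,ds\Big)\,n_0\cdot GY_0\,du\,d\om .
\]
The inner integral equals $\bar\ka$ on an interval of length $\ell-2r$. It is bounded by $\|\ka\|_{L^1}$ on two adjacent intervals of length $2r$, and it vanishes elsewhere. The lower bound follows for large $\ell$.
\end{proof}

\subsection{Finite dimensional part}

Fix $\eta\in C_0^\infty(I_3)$ with $\int\eta\,ds=1$. For $|q|\le ct_2$ and $|e|=1$, consider \eqref{lim} along the line $q+ce(t-t_2)$.

\begin{definition}
For an amplitude $V$ and $Y\in L^2(S^2)$, let $\cB Y\in\R^3$ be the derivative of $\int_{t_2}^TN(t,Z)\,dt$ at $Z=V$ in the direction $\eta(s)Y(\om)$. Put $\Gamma(q,e,V)=\cB\cB^*$.
\end{definition}

Let $e,n,n'$ be an orthonormal basis. Put $V^*=s\,G^*n$ on $\cO\cap\{s<-s_2\}$, and $V^*=0$ elsewhere, with $G$ taken at $v=ce$. The next lemma is proved in Appendix B.

\begin{lemma}\label{rank}
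i) The operator $\cB$ is smooth in $(q,e)$, linear and continuous in $V\in H^{-3}$, and depends only on $V|_{s<-s_2}$.

ii) For $V=V^*$, the determinant of $\Gamma$ is a positive constant independent of $q,e,n$. Moreover, $\cB(G^*n')=0$.
\end{lemma}

\subsection{Exact cancellation}

Consider the solution with data
\[
q(0)=0,\qquad p(0)=p,\qquad w(0)=w_0+V+Ah,
\]
where $V\in H^{-3}$ is supported in $\overline{\cO}$ and $A\ge0$. For $t_2\le t\le T$, neither $w_0$ nor $h$ exerts a force. So $(q,p,w-w_0-Ah)$ also solves \eqref{sys} on this interval, and from now on $Z$ and $\Pi$ refer to this solution. By Proposition \ref{exist},
\begin{equation}\label{R}
Z(t)=V+R(t),\qquad R(t_2)=0\ \text{ for }s<-s_2,
\end{equation}
where $R(t)$ is smooth and bounded in every $H^l$ uniformly in $p,w_0,V,A$. We put
\[
\ve=1/|p(t_2)|,\qquad e=\ve\,p(t_2),\qquad \Gamma=\Gamma(q(t_2),e,V).
\]

Let $\de$ denote the derivative along a variation of $(p,w_0,V)$. We look for variations which act at time $T$ as a translation by a vector $a\in\R^3$. Accordingly, the \emph{residual} of a variation and a vector $a$ is
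\begin{equation}\label{res}
\cN=\Big(\de q(T)-a,\ \ \big[\de Z(T)+(a\cdot\om)\pa_sZ(T)\big]\big|_{\cO_T},\ \ \de\Pi(T)\Big).
\end{equation}
The derivative of white noise is not in $L^2$, so translations need a separate control. Fix $\zeta\in C_0^\infty(-s_4-1,-s_2)$ equal to $1$ on $[-s_4,-s_2-\ell]$, and define the skew-symmetric operator
\[
\cT_a=-(a\cdot\om)\big(\zeta\pa_s+\tfrac12\zeta'\big).
\]
A \emph{control} is an element $\fc=(a,k,\lambda)$ of $\mathcal C=\R^3\times L^2(\cO_T)\times\R^3$. It defines the variation
\begin{equation}\label{dV}
\de p=0,\qquad \de w_0=0,\qquad \de V=\cT_aV+k+\eta\,\cB^*\lambda .
\end{equation}
Let $\Lambda\fc$ be its residual, with the same $a$. The terms with $\pa_sV$ cancel on $\cO_T$, and the second component of $\Lambda\fc$ is
\begin{equation}\label{second}
k+\big[\de R(T)+(a\cdot\om)\pa_sR(T)\big]\big|_{\cO_T}.
\end{equation}
Thus $\Lambda$ is a bounded operator in $\mathcal C$.

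\begin{lemma}\label{control}
For all $M,\de_0>0$ there exist $\ve_0\in(0,1)$ and $C$, independent of $p,w_0,A$, with the following property. If $\|V\|\le2M$, $\det\Gamma\ge\de_0$ and $\ve\le\ve_0$, then

i) the operator $\operatorname{diag}(1,1,\ve^{-1})\Lambda$ has an inverse of norm at most $C$;

ii) every variation with $\cN=0$ satisfies $\de X_T=0$.
\end{lemma}

\begin{proof}
i) The variation \eqref{dV} is supported in $s<-s_2$. Hence $\de q$, $\de p$, $\de R$ and $\de\Pi$ vanish at $t=t_2$. Also $\|\de V\|_{H^{-4}}\le C|\fc|$. By \eqref{R}, Section \ref{heavy} applies on $[t_2,T]$ with constants depending only on $M$.

At $\ve=0$ we have $\de q\equiv0$ and $\de Z\equiv\de V$. Further, $R(T)-R(t_2)=O(\ve)$ and $\de R(T)=O(\ve|\fc|)$ in $H^1$, while $R(t_2)$ vanishes on $\cO_T$. By Lemma \ref{rank} i), the operator $\cB$ is the same for $Z(t_2)$ and for $V$. Now \eqref{lim} and \eqref{second} give
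\[
\operatorname{diag}(1,1,\ve^{-1})\Lambda\fc=\big(-a,\ k,\ \Gamma\lambda+\mathcal L(a,k)\big)+O(\ve|\fc|),
\]
where $\mathcal L$ is linear with norm at most $C(M)$. Since $\|\Gamma\|\le C(M)$ and $\det\Gamma\ge\de_0$, the leading triangular operator has a bounded inverse. This proves i) for small $\ve_0$.

ii) Let $\cN=0$. In the variation of \eqref{Pi} at time $T$, the contributions of $\de q=a$ and of $\de Z=-(a\cdot\om)\pa_sZ$ cancel after integration by parts in $s$. Since $v'(p(T))=O(\ve)$, what remains is
\[
0=\de\Pi(T)=(I+O(\ve))\,\de p(T).
\]
So $\de p(T)=0$. On $\cO_T$ we have $w(T)=Z(T)-m\ka_T+Ah$ and $\pa_sh=0$. It follows that $\de w(T)+(a\cdot\om)\pa_sw(T)=0$ there. By the definition of $f_T$, this means that $\de f_T=0$ on $\cW$.
\end{proof}

\section{Gradient estimate}

Here we prove Proposition \ref{grad}. In this section and the next, $\E$ and $\mathbb P$ refer to the white noise $W$ on $\cO$, with $x$ fixed.

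\begin{lemma}\label{ibp}
Let $k(W)\in L^2(\cO)$ and $a(W)\in\R^3$ be $C^1$ functions on $H^{-3}$, bounded together with their derivatives by $b$. Then there is a random variable $\Xi$ with $\E\,\Xi^2\le Cb^2$ such that
\[
\E\big[\Psi'(W)(k+\cT_aW)\big]=\E[\Psi\,\Xi]
\]
for every bounded $C^1$ function $\Psi$ on $H^{-3}$ whose derivative grows at most exponentially.
\end{lemma}

\begin{proof}
For the term with $k$ this is Gaussian integration by parts. The Gaussian divergence of $k$ has second moment at most $\beta\,\E\|k\|_{L^2}^2+\E\|k'\|_{HS}^2$, where $\|k'\|_{HS}$ is the Hilbert--Schmidt norm on $L^2(\cO)$ \cite[Section 1.3]{Nu}. This is at most $Cb^2$, since the embedding $L^2(\cO)\subset H^{-3}$ is Hilbert--Schmidt.

Next write $\cT_a=\sum a_i\cT_i$. Each $\cT_i$ generates a group of smooth changes of variable, normalized to be orthogonal in $L^2(\cO)$. This group preserves the law of $W$, and its orbits through $W\in H^{-2}$ are differentiable in $H^{-3}$. Differentiating $\E(a_i\Psi)(e^{\tau\cT_i}W)$ at $\tau=0$, we get
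\[
\E[a_i\,\Psi'(W)\cT_iW]=-\E[\Psi\,a_i'(W)\cT_iW].
\]
Finally, $|a_i'(W)\cT_iW|\le Cb\|W\|_{H^{-2}}$.
\end{proof}

\noindent{\it Step i) Choice of constants.} The space $L^2(\cO)$ lies in the support of the law of $W$. By Lemma \ref{rank} and compactness in $(q,e)$, there is $\de_0>0$ such that
\begin{equation}\label{prob}
\mathbb P\big(\det\Gamma(q,e,W)>2\de_0\big)\ge2\de_0,\qquad |q|\le ct_2,\quad |e|=1 .
\end{equation}
Choose $M$ with $\mathbb P(\|W\|>M)\le\de_0$, and take $\ve_0$ from Lemma \ref{control}.

Compare two solutions with the same $x$ and $V$, where $\|V\|\le M$, one with $A=0$ and one with $A=A_0$. Their trajectories agree up to time $t_1$. On $[t_1,t_2]$ the amplitude $w_0$ exerts no force, and the force of $V$ and of $w(t)-w(0)$ is bounded by $C(M)$. By Lemma \ref{kick}, the two momenta at time $t_2$ differ by at least $A_0|\bar\ka|/4-C(M)$. Fix $A_0$ so that this exceeds $4/\ve_0$. Then at least one of the two solutions has $|p(t_2)|\ge2/\ve_0$.
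\medskip

\noindent{\it Step ii) The cutoff.} Let $0\le\psi\le1$ be smooth, with $\psi=0$ on $(-\infty,1]$ and $\psi=1$ on $[2,\infty)$. For $A\in\{0,A_0\}$ put $V=W-Ah$ and
\[
\chi_A(x,W)=\psi\big(3-\|V\|^2/M^2\big)\,\psi\big(\ve_0|p(t_2)|\big)\,\psi\big(\det\Gamma/\de_0\big),\qquad \chi=\chi_0+\chi_{A_0}.
\]
Lemma \ref{control} applies wherever $\chi_A>0$. We claim that
\begin{equation}\label{low}
\inf_x\ \E\chi(x,W)>0 .
\end{equation}
Indeed, let $V$ itself be a white noise, and select the value of $A$ which gives the larger $|p(t_2)|$. This choice and the resulting $(q(t_2),e)$ depend only on $x$ and $V|_{s>-s_2}$. They are therefore independent of $V|_{s<-s_2}$. By \eqref{prob} and Step i), all three factors of the selected cutoff equal $1$ with probability at least $\de_0$. Thus
\[
\E\chi_0(x,W)+\E\chi_{A_0}(x,W+A_0h)\ge\de_0 .
\]
By the Cameron--Martin formula and the Cauchy--Schwarz inequality, the second term is at most $C(\E\chi_{A_0}(x,W))^{1/2}$. This proves \eqref{low}.
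\medskip

\noindent{\it Step iii) Transfer of the derivative.} Let $\xi\in\R^3\times L^2(\cW)$ be a unit variation of $x$, and let $\cN_\xi\in\mathcal C$ be its residual with $a=0$. On the set $\{\chi_A>0\}$ define
\[
\fc=(a,k,\lambda)=-\Lambda^{-1}\cN_\xi .
\]
The sum of $\xi$ and the variation \eqref{dV} has zero residual. Put $\Psi(x,W)=g(X_T)$, a smooth function by Proposition \ref{exist}. Lemma \ref{control} ii) gives
\begin{equation}\label{transfer}
\pa_\xi\Psi=-\Psi'(W)(\tilde k+\cT_aW),\qquad \tilde k=k+\eta\cB^*\lambda-A\cT_ah\in L^2(\cO).
\end{equation}

We now bound the coefficients on $\{\chi_A>0\}$. By Proposition \ref{exist} with $j=4$, the functions $\chi_A$, $\cB$, $\Lambda$, $\cN_\xi$ and their first derivatives are bounded there by $e^{C(1+\|w_0\|)}$. By Lemma \ref{control} i),
\[
\|\Lambda^{-1}\|\le C|p(t_2)|\le C(1+|p|+\|w_0\|).
\]
The derivative of $\Lambda^{-1}$ is $-\Lambda^{-1}\Lambda'\Lambda^{-1}$. Hence $\chi_A\tilde k$ and $\chi_Aa$, extended by zero, satisfy the conditions of Lemma \ref{ibp} with $b=\Theta(x)$.

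Multiply \eqref{transfer} by $\chi_A$, apply Lemma \ref{ibp}, and sum over $A$. Including the term $\pa_\xi\chi$ in $\Xi$, we obtain
\begin{equation}\label{bel}
\pa_\xi\,\E[\chi\Psi]=\E[\Psi\,\Xi],\qquad \E\,\Xi^2\le C\Theta^2,
\end{equation}
where $\Xi$ does not depend on $g$.
\medskip

\noindent{\it Step iv) Conclusion.} Define $\tilde g=\E[\chi\Psi]/\E\chi$. Then $|\tilde g|\le1$. The variable $\Psi$ has mean $P_Tg$ and variance $\sigma^2$, so \eqref{low} gives $|\tilde g-P_Tg|\le C\sigma$. Applying \eqref{bel} to $g$ and to the constant $1$, we find
\[
|\pa_\xi\tilde g|=\frac{|\E[(\Psi-\tilde g)\,\Xi]|}{\E\chi}\le C\Theta\,\sigma .
\]
Enlarging the constant in $\Theta$, we obtain Proposition \ref{grad}.\qed

\section{Nondegeneracy of diffusion}

Here we prove Proposition \ref{cob}. We construct a variation of the incoming wave which displaces the particle but leaves $X_T$ unchanged.
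\medskip

\noindent{\it Step i)} Take $A=0$, $w_0=0$, a large $p(0)$, and $W=0$ for $s>-s_2$. This determines $e$ and an arbitrarily small $\ve$. Complete $e$ to an orthonormal basis $e,n,n'$, and put $W=V^*$. By Lemma \ref{rank} ii), Lemma \ref{control} applies with constants $M,\de_0$ independent of $\ve$.

Consider the variation $\de W=\eta Y$ with $Y=G^*n'$. At $\ve=0$, formula \eqref{lim} gives $\de p(t)=\int y_{\eta Y}\,d\om$. Using $\de\dot q=v'(p)\,\de p$ and \eqref{yint}, we get
\[
n'\cdot\de q(T)=\ve\,c\,\bar\ka\int_{S^2}\al^{-1}|G^*n'|^2\,d\om+O(\ve^2).
\]
Since $\cB Y=0$, the residual of this variation with $a=0$ is $(O(\ve),O(\ve),O(\ve^2))$. By Lemma \ref{control} i), it is cancelled by a control of size $O(\ve)$. That control changes $\de q(T)$ by $O(\ve^2)$ only. So for small $\ve$ the total variation satisfies
\[
\de X_T=0,\qquad n'\cdot\de q(T)\ne0 .
\]

\noindent{\it Step ii)} Fix these data, and also $Y$ and $n'$. By continuity, the same construction works for all $(x,W)$ in a neighbourhood of the data, and this neighbourhood has positive probability. Normalize the variation so that $n'\cdot\de q(T)=1$. Let $\chi\ge0$ be a smooth bump function with sufficiently small support around the data. Apply Lemma \ref{ibp} to $\Psi=e^{i\tau n'\cdot q(T)}g(X_T)$ with cylindrical $g$ and real $\tau$:
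\[
i\tau\,\E\big[\chi\,e^{i\tau n'\cdot q(T)}g(X_T)\big]=\E\big[\Xi\,e^{i\tau n'\cdot q(T)}g(X_T)\big].
\]
Here $\Xi$ does not depend on $\tau$ or $g$. By the monotone class theorem, the identity extends to bounded measurable $g$.

Suppose that $q(T)+U(X_T)=U(X_0)$ almost surely, and take $g=e^{i\tau n'\cdot U}$. Then $|\tau|\,\E\chi\le\E|\Xi|$ for almost every $x$ and all $\tau$. Hence $\E\chi=0$ for almost every $x$, which is a contradiction.\qed

\appendix
\section{Plane wave representation}

Put $C_0=(8\pi^2)^{-1/2}$ and $f(s,\om,t)=w(s-t,\om,t)$. For a distribution $k$ on $\R\times S^2$ write $[k](x)=C_0\int_{S^2}k(x\cdot\om,\om)\,d\om$. This is $C_0$ times the adjoint of the Radon transform $\mathcal R$.

The Coulomb potential $\phi_0=-(4\pi|x|)^{-1}*\rho$ equals $-[\ka]$, because $\int_{S^2}\de(x\cdot\om)\,d\om=2\pi/|x|$. Hence $\rho=\Delta\phi_0=-[\ka'']$. Also $[\om\ka'']=0$ by parity. The fields are given by
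\begin{align*}
E&=\nabla\phi_0(x-q)-[\pa_sf],& B&=-[\om\times\pa_sf]&&\text{for \eqref{M}},\\
\phi&=\phi_0(x-q)+[\om\cdot f],& \dot\phi&=-[\om\cdot\pa_sf]&&\text{for \eqref{S}}.
\end{align*}
The last equation of \eqref{sys} reads $(\pa_t+\pa_s)f=-\ka'(s-q\cdot\om)Jv$. In the case \eqref{M} it gives, with $\ka''$ evaluated at $s-q\cdot\om$,
\begin{align*}
\dot E&=[\pa_s^2f]+[(\om(\om\cdot v)+Jv)\ka'']=\curl B-v\rho(x-q),\\
\dot B&=[\om\times\pa_s^2f]=-\curl E .
\end{align*}
The two constraints hold since $\om\cdot f=0$. In the case \eqref{S} the same computation confirms the formula for $\dot\phi$ and gives $\ddot\phi=[\om\cdot\pa_s^2f]=\Delta\phi-\rho(x-q)$.

The Coulomb field exerts no force on the particle. So in both cases
\[
\dot p=\int\ka_t'\big(w+v\times(\om\times w)\big)=\int\al\ka_t'\,Gw .
\]

Finally, Plancherel's theorem gives $C_0\|\mathcal R\varphi\|_{L^2}=\|(-\Delta)^{-1/2}\varphi\|_{L^2}$ and $C_0\|\pa_s\mathcal R\varphi\|_{L^2}=\|\varphi\|_{L^2}$. Let $f$ be a white noise with covariance $\beta^{-1}J$, and $q=0$. Then $\phi-\phi_0$ and $\dot\phi$ have covariances $(-\beta\Delta)^{-1}$ and $\beta^{-1}$. Likewise, $E-\nabla\phi_0$ and $B$ both have covariance $\beta^{-1}$ times the projection onto divergence free fields. The cross covariances vanish by the symmetry $(s,\om)\mapsto(-s,-\om)$. These are the Gaussian equilibrium states of the free fields.

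\section{Computing $\cB$}

Here we prove Lemma \ref{rank}. Primes on $\al$ and $G$ indicate evaluation at $\om'$. The function $y_{\eta Y}$ vanishes outside $t_3<t<T$. Differentiating \eqref{lim} and integrating one of the two terms by parts in $t$, we obtain
\begin{equation}\label{B}
\cB Y=-c\int_{t_3}^T\!\!\iint\Big(\frac\om\al-\frac{\om'}{\al'}\Big)\ y_{\eta Y}(t,\om)_\perp\cdot\dot y_V(t,\om')\ d\om\,d\om'\,dt .
\end{equation}
For $t\ge t_3$ the window lies in $s\le-s_2-\ell$. This proves i).

Since $du=\al\,dt$ and $\ka$ is even,
\begin{equation}\label{yint}
\int_{t_3}^Ty_{\eta Y}\,dt=\frac{\bar\ka}{\al}\,GY,\qquad \dot y_{V^*}=-\bar\ka\,\al\,GG^*n\quad(t_3\le t\le T).
\end{equation}
The function $G^*n$ is real analytic in $\om$. It equals $n$ at $\om=e$ in the case \eqref{M}, and at $\om=n$ in the case \eqref{S}. So it is nonzero almost everywhere. Symmetry under the orthogonal maps fixing $e$ gives, for $y\perp e$,
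\[
\int\al'\,(y\cdot G'G'^*n)\,d\om'=a_0\,(y\cdot n),\qquad \int\om'\,(y\cdot G'G'^*n)\,d\om'=b_0\,(y\cdot n)\,e ,
\]
where $a_0=\int\al|G^*n|^2d\om>0$ and $b_0\in\R$. Substituting into \eqref{B}, we find for $V=V^*$
\begin{equation}\label{Bstar}
\cB Y=c\,\bar\ka^2\int_{S^2}\frac{G^*n\cdot Y}{\al}\Big(a_0\frac\om\al-b_0e\Big)d\om .
\end{equation}
If $\cB^*\lambda=0$, then $a_0\,\lambda\cdot\om=b_0(\lambda\cdot e)(1-c\,e\cdot\om)$ for all $\om$. The even part of this identity gives $b_0\,\lambda\cdot e=0$, and then $\lambda=0$. Hence $\det\Gamma>0$. Formula \eqref{Bstar} does not contain $q$ and is covariant under rotations, so this determinant is a constant.

For $Y=G^*n'$, the factor $G^*n\cdot G^*n'$ is odd under each of the reflections $n\mapsto-n$ and $n'\mapsto-n'$. In the basis $e,n,n'$, each component of the remaining factor in \eqref{Bstar} is even under at least one of them. Therefore $\cB Y=0$.\qed

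\end{document}
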